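\documentclass[a4paper,12pt]{amsart}

\title{Taub-Bolt flows to Taub-NUT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\gB}{g_{\mathrm{Bolt}}}
\newcommand{\gN}{g_{\mathrm{NUT}}}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\R}{\mathbb R}

\begin{document}

\begin{abstract}
We prove the conjecture of Holzegel, Schmelzer and Warnick on the unstable mode of the Taub-Bolt metric. After any sufficiently small perturbation in the unstable direction that shrinks the bolt, the Ricci flow forms a Type I singularity, located exactly at the bolt and modelled on the FIK shrinker. The flow continues through the singularity on $\R^4$ and converges to Taub-NUT. This follows from a sharp criterion for finite time blow up of $U(2)$-symmetric flows whose energy is at most that of Taub-Bolt.
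\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Ricci flow
\[
\partial_t g=-2\Ric(g)
\]
leaves a Ricci flat metric fixed. When that metric is unstable, one would like to know where nearby solutions go. This is a global question, since they may have to pass through singularities and change topology before they settle down. This paper answers it for the perturbations which shrink the bolt of the Taub-Bolt metric $\gB$ of Page \cite{Page} on $M=\mathbb{CP}^2\setminus\{\mathrm{pt}\}$. The bolt is the zero section of $M\cong\mathcal O(-1)$.

The Lichnerowicz Laplacian $\Delta_L=\Delta+2\Rm$ of $\gB$ has a positive eigenvalue \cite{BO,HughesAncient}. Holzegel, Schmelzer and Warnick \cite{HSW} studied the resulting instability numerically. Their simulations lead to the following conjecture, which we take on the complete manifold as in \cite{Hughes}. If $\gB$ is perturbed in the unstable direction so that the bolt becomes smaller, then the bolt collapses in finite time, the curvature blows up only there, and after surgery the flow converges to the Taub-NUT metric $\gN$ on $\R^4$. The singularity is expected to be modelled on the shrinking K\"ahler Ricci soliton FIK of Feldman, Ilmanen and Knopf \cite{FIK}.

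The closest earlier result is due to Hughes \cite{Hughes}. Adapting an argument of Stolarski \cite{Stol}, he found a flow which initially equals $\gB$ outside a compact set, forms an FIK singularity, and converges to $\gN$ after surgery. Its initial metric contains a large piece of FIK, so it is not close to $\gB$. The possibility that the curvature blows up on a whole neighbourhood of the bolt was also left open. Near $\gB$, dynamical instability is known \cite{HughesL2,KO}, and there is an ancient solution coming out of $\gB$ \cite{HughesAncient}, but these results do not follow the flow once it has moved away. At the other end, Kim and Ozuch \cite{KOblow} recently proved that on closed manifolds a flow which comes close to FIK forms an FIK singularity and can be continued through it; see also \cite{IKS,Shin}. What has been missing is a proof that small perturbations of $\gB$ become singular at all.

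We call a tensor \emph{invariant} if it is preserved by $U(2)$ and by complex conjugation. Invariant metrics have the form
\begin{equation}\label{metric}
g=ds^2+b^2(s)(\sigma_1^2+\sigma_2^2)+c^2(s)\sigma_3^2,
\end{equation}
where $s$ is the distance to the bolt. We scale $\gB$ and $\gN$ so that $c\to4$ at infinity. Proposition \ref{mode} shows that on invariant tensors $\Delta_L$ has exactly one positive eigenvalue, which is simple. Let $k$ be the unit eigentensor which decreases the area of the bolt.

\begin{theorem}\label{main}
Let $h$ be an invariant symmetric $2$-tensor with $|\nabla^jh|=O(s^{-2-j})$ for all $j\geq0$. Suppose that $\langle h,k\rangle_{L^2}>0$; for example, $h=k$. Then for all sufficiently small $\epsilon>0$, the Ricci flow $g(t)$ starting at $\gB+\epsilon h$ has the following properties.
\begin{enumerate}[i)]
\item It becomes singular at a finite time $T$. The area of the bolt tends to zero, and the curvature blows up exactly on the bolt.
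\item The singularity is of Type I, and $(T-t)^{-1}g(t)$, based at the bolt, converges smoothly to FIK as $t\uparrow T$.
\item Away from the bolt, $g(t)$ converges smoothly to a metric $g(T)$. The completion of $g(T)$ is $\R^4$ with one conical point, modelled on the asymptotic cone of FIK.
\item There is a smooth complete Ricci flow $g^+(t)$, $t>T$, on $\R^4$ which converges to $g(T)$ as $t\downarrow T$, smoothly away from the conical point and in the pointed Gromov-Hausdorff sense. Near time $T$ it satisfies $|\Rm|\leq C/(t-T)$.
\item The flow $g^+(t)$ is immortal and converges to $\gN$ in the pointed Cheeger-Gromov sense as $t\to\infty$.
\end{enumerate}
If instead $\langle h,k\rangle_{L^2}<0$, then for all sufficiently small $\epsilon>0$ the flow starting at $\gB+\epsilon h$ is immortal.
\end{theorem}

Theorem \ref{main} is a consequence of a result which is not perturbative. It concerns a class $\G$ of invariant metrics defined by first order inequalities and decay conditions (Definition \ref{class}), and an energy $\E$ which decreases along the flow (Definition \ref{energy}). This energy is a normalisation of minus the functional $\lambda_{\mathrm{ALF}}$ of Kim and Ozuch \cite{KO}, which builds on \cite{Has,DO}. Put $u=c/b$, and let $u_*\approx0.397$ be the maximum of $u$ for $\gB$.

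\begin{theorem}\label{threshold}
Let $g_0\in\G$ satisfy $\E(g_0)\leq\E(\gB)=\frac54$.
\begin{enumerate}[a)]
\item If $\max_Mu>u_*$, then the Ricci flow starting at $g_0$ has properties i)--v).
\item If $\max_Mu<u_*$, then the Ricci flow starting at $g_0$ is immortal.
\item If $\max_Mu=u_*$, then $g_0$ is isometric to $\gB$.
\end{enumerate}
\end{theorem}

The constant $\frac54$ cannot be increased in part a); see Remark \ref{sharp}. We also obtain a flow which joins the two instantons.

\begin{corollary}\label{ancient}
There is an ancient Ricci flow on $M$ which converges to $\gB$ as $t\to-\infty$ and has properties i)--v).
\end{corollary}

The main new ingredient is a sharp inequality of Penrose type, Proposition \ref{penrose}: among invariant metrics with $R\geq0$ and $\max u=u_*$, Taub-Bolt has the least ADM mass. For other mass bounds on ALF manifolds see \cite{KW,AKK}. The energy of $g$ is the mass of a conformal metric with $R\geq0$, and $u$ is conformally invariant. Hence a flow with energy below $\frac54$ can never cross the level $\max u=u_*$. If it stayed above this level for all time, it would subconverge to Taub-NUT away from the bolt, and a maximum principle shows that this forces the bolt to collapse.

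Several other ideas are borrowed. The form of Theorem \ref{threshold} is that of the ground state dichotomies of \cite{PS,KM}. Turning a weighted mass into an ordinary one by a conformal change is an idea of Law, Lopez and Santiago \cite{LLS}. The study of $b_s-u$, and the argument that a $U(2)$-symmetric shrinker is K\"ahler, follow Appleton \cite{App}. Continuation through a conical singularity was proposed in \cite{FIK} and carried out on closed manifolds in \cite{GS,KOblow}; we give a direct argument in our setting. Part v) rests on the following theorem of Di Giovanni.

\begin{theorem}[{\cite[Theorem 1]{DG}}]\label{DG}
Let $g_0$ be a complete metric of the form \eqref{metric} on $\R^4$ with $u\leq1$, $b_s,c_s\geq0$, $|\Rm|=O(s^{-2-\epsilon})$ for some $\epsilon>0$, and $c\to4$. Then the Ricci flow starting at $g_0$ is immortal and converges to $\gN$ in the pointed Cheeger-Gromov sense.
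\end{theorem}

We do not treat perturbations without symmetry, the uniqueness of $g^+$, or the long time behaviour in case b).

\medskip
\noindent Outline of the paper:

Section \ref{models} describes the three model metrics. Section \ref{flowG} proves estimates for Ricci flow in $\G$. Section \ref{sing} shows that every finite time singularity in $\G$ has properties i)--v). Section \ref{energysection} proves the mass inequality and Theorem \ref{threshold}. Section \ref{final} proves Theorem \ref{main} and Corollary \ref{ancient}.

\section{The Taub-NUT, Taub-Bolt and FIK metrics}\label{models}

\subsection{Invariant metrics}
In \eqref{metric}, the $\sigma_i$ form a Milnor coframe with $\sum\sigma_i^2$ the unit round metric on $S^3$. For a smooth metric on $M$, the function $b$ is even with $b_0:=b(0)>0$, and $c$ is odd with $c_s(0)=1$. On $\R^4$ both are odd, with derivative $1$ at the origin. We write
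\[
u=\frac cb,\qquad p=b_s,\qquad q=c_s,\qquad \chi=\frac pu,\qquad J=b^2c .
\]
Radial functions are integrated against $dV=2\pi^2J\,ds$. The metric is K\"ahler for the standard complex structure exactly when $\chi\equiv1$. In the obvious orthonormal frame, the components of the curvature are constant multiples of
\begin{equation}\label{curv}
\begin{gathered}
K_{01}=-\frac{b_{ss}}b,\qquad K_{03}=-\frac{c_{ss}}c,\qquad K_{12}=\frac{4-3u^2-p^2}{b^2},\\
K_{13}=\frac{u^2}{b^2}-\frac{pq}{bc},\qquad K_*=\frac{q-up}{b^2}.
\end{gathered}
\end{equation}
The Ricci eigenvalues are $\Ric_0=2K_{01}+K_{03}$, $\Ric_1=\Ric_2=K_{01}+K_{12}+K_{13}$ and $\Ric_3=K_{03}+2K_{13}$. It follows that
\begin{align}
\Ric_3-\Ric_0&=\frac{2u}{b}\Big(\chi_s-\frac ub(\chi^2-1)\Big),\label{r30}\\
J_{ss}&=c(4-u^2+p^2)+2bpq-\tfrac12JR.\label{Jss}
\end{align}

Along a Ricci flow, time derivatives are taken at fixed points of the manifold, so that $[\partial_t,\partial_s]=\Ric_0\,\partial_s$. With $\Box=\partial_t-\Delta$, we have
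\begin{equation}\label{box}
\Box\log u=\frac{4(1-u^2)}{b^2},\qquad \Box b^2=4u^2-8-4p^2,\qquad \Box c^2=-4u^4-4q^2 .
\end{equation}
Put $y=p-u$ and $\mathcal L=\Box+2\frac qc\partial_s$. Differentiating gives
\begin{align}
p_t&=p_{ss}+\frac qcp_s+\frac1{b^2}\Big(4p-p^3-6u^2p+4uq-\frac{pq^2}{u^2}\Big),\label{pe}\\
\mathcal Lq&=\frac1{b^2}\big(8u^3p-2p^2q-6u^2q\big),\label{qe}\\
y_t&=y_{ss}+\frac qcy_s-\frac1{b^2}\Big(\frac{q^2}{u^2}+4q+y^2+3u^2-4\Big)y,\label{ye}\\
\chi_t&=\chi_{ss}+\Big(\frac{3q}c-\frac{2p}b\Big)\chi_s-\frac{2p}b\Big(\frac{2q}c-\frac pb\Big)\Big(\chi-\frac1\chi\Big).\label{chie}
\end{align}

\subsection{Taub-NUT and Taub-Bolt}
For $m\in\R$, let $g_m$ be the Ricci flat metric given by
\[
ds=\frac{d\rho}{\sqrt F},\qquad b^2=4(\rho^2-1),\qquad c^2=16F,\qquad F=\frac{\rho^2-2m\rho+1}{\rho^2-1}.
\]
It satisfies $p=\rho u$ and $J_s=16\rho(1+F)-16m$. If $m<1$, then $c$ is bounded away from zero. The metric $g_1$ is $\gN$. If $m>1$, then $c$ vanishes at $\rho_m=m+\sqrt{m^2-1}$, where $b>0$ and $q=2/\rho_m$. Thus $q=1$ there exactly when $m=\frac54$, and $g_{5/4}=\gB$.

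\begin{lemma}\label{flat}
A Ricci flat metric \eqref{metric} on $(0,\infty)\times S^3$ with $p\geq u$ and $c\to4$ at infinity is isometric to an end of some $g_m$.
\end{lemma}

\begin{proof}
Since $(b^2)_s\geq2c$, we have $b\to\infty$. By \eqref{r30}, $\chi^2=1+Nb^2$ for a constant $N\geq0$. The equation $K_{12}+2K_{13}=0$ reads $b\chi^2\,d(c^2)/db=4b^2-(1+\chi^2)c^2$. The condition $c\to4$ forces $N=\frac14$, and the solutions of this linear equation are then the $g_m$.
\end{proof}

On $\gB$ we have $\rho\geq2$, $p<2$ and $q=(5\rho^2-8\rho+5)/(\rho^2-1)^2\in(0,1]$. Also
\[
u^2=X(\rho):=\frac{4\rho^2-10\rho+4}{(\rho^2-1)^2},\qquad \frac{J_s}{b^2}=H(\rho):=\frac{8\rho^3-15\rho^2+5}{(\rho^2-1)^2}.
\]
Direct calculation gives
\begin{equation}\label{HJ}
X'=-\frac{2(4\rho^3-15\rho^2+12\rho-5)}{(\rho^2-1)^3},\qquad H'=\rho X',\qquad 2\rho H=4+(3\rho^2-1)X.
\end{equation}
The cubic is negative at $\rho=2$ and increasing for $\rho>2$. So $u$ has a single critical point $s_*$ away from the bolt, a nondegenerate maximum with value $u_*$.

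We regard $\rho$ and $H$ as functions of $u^2$, denoted by $\rho_-,H_-$ on the branch $s\leq s_*$ and by $\rho_+,H_+$ on the branch $s\geq s_*$. By \eqref{HJ}, $H_\pm$ is $C^1$ up to $u_*^2$, with derivative $\rho_\pm$. Moreover
\begin{equation}\label{Hasym}
H_-(0)=1,\qquad H_+=4u-\tfrac54u^2+O(u^3),\qquad \rho_+u=2+O(u).
\end{equation}
At $s_*$ we have $q=up$, so $K_{12}+2K_{13}=0$ gives $3p^2=4-u_*^2$. In particular $u_*<\frac23$, because $p\geq2u$ gives $13u_*^2\leq4$, and
\begin{equation}\label{Hstar}
H_\pm(u_*^2)=3u_*p<2\sqrt3\,u_*.
\end{equation}

\subsection{FIK}
The FIK soliton \cite{FIK}, normalised by $\Ric+\nabla^2f=\frac12g$, is given by
\begin{equation}\label{FIK}
\chi=1,\qquad u^2=\frac{(b^2-4)(b^2-4+4\sqrt2)}{\sqrt2\,b^4},\qquad f=\frac{b^2}{2\sqrt2},\qquad b\geq2.
\end{equation}
Here $u^2$ increases with $b^2$ at a positive rate, and $(u,p,q)\to(2^{-1/4},2^{-1/4},2^{-1/2})$ at infinity. Consequently
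\begin{equation}\label{FIKric}
\Ric_1-\Ric_3=f_s\Big(\frac qc-\frac pb\Big)=\frac{q-u^2}{\sqrt2}>0
\end{equation}
everywhere, including on the bolt.

We need a rigidity statement which allows the metric to be singular at $s=0$. The first half of the proof adapts \cite[Section 6]{App}. Throughout, $C$ and $\kappa$ denote large and small positive constants.

\begin{lemma}\label{shrinker}
Let $g$ be a metric \eqref{metric} on $(0,\infty)\times S^3$ with $R\geq0$ and $\Ric+\nabla^2f=\frac12g$, where $f$ is radial and $\int e^{-f}dV<\infty$. Suppose that $\chi$ is bounded near $s=0$ and that
\[
u\leq1,\quad u\leq p\leq C,\quad \kappa s\leq c\leq Cs,\quad |q-1|\leq C\sqrt u,\quad |\Rm|\leq Cb^{-2}.
\]
Then either $b=c=s$, or $g$ is FIK.
\end{lemma}

\begin{proof}
Under the Ricci flow, $u_t=f_su_s$ and $\chi_t=f_s\chi_s$. By \eqref{box}, $Je^{-f}(\log u)_s$ is nonincreasing. It is integrable at infinity, so it tends to zero. Hence $u_s\geq0$, that is, $q/c\geq p/b$.

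By \eqref{chie}, $\Theta=c^3b^{-2}e^{-f}\chi_s$ is then nondecreasing. It too is integrable at infinity, so $\Theta\leq0$. Since $R+|\nabla f|^2-f$ is constant and $R\geq0$, the function $f$ is bounded below. If $\Theta$ were negative somewhere, we would have $\chi_s\leq-\kappa/s$ for small $s$, and $\chi$ would be unbounded. So $\Theta\equiv0$, and \eqref{chie} gives $\chi\equiv1$.

Now \eqref{r30} gives $f_{ss}=qf_s/c$. Thus $f=aY+\mathrm{const}$, where $Y=b^2$, and $a>0$ by integrability. Also $q=d(c^2)/dY$. The equation $\Ric_1+pf_s/b=\frac12$ becomes
\[
\frac{d}{dY}(Yc^2)-aYc^2=2Y-\frac{Y^2}4 .
\]
Since $c^2\leq Y$, the solution is the polynomial
\[
Yc^2=\frac{Y^2-8Y}{4a}+\frac{Y-4}{2a^2}+\frac1{2a^3}.
\]
Let $Y_0=\lim_{s\to0}Y$; the polynomial vanishes there. If $Y_0=0$, then $a=\frac14$ and $b=c=s$. If $Y_0>0$, then $u\to0$ and so $q\to1$ as $s\to0$. The differential equation then gives $Y_0=4$, whence $a^2=\frac18$. This is \eqref{FIK}.
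\end{proof}

\section{Ricci flow in $\G$}\label{flowG}

\begin{definition}\label{class}
Let $\G$ be the set of complete invariant metrics on $M$ such that
\begin{enumerate}[i)]
\item $u\leq1$, \ $u\leq p\leq\frac94$ \ and \ $0\leq q\leq\frac2{\sqrt3}$;
\item $c\to4$, $R=O(s^{-4})$ and $|\nabla^j\Rm|=O(s^{-3-j})$ for all $j\geq0$, as $s\to\infty$.
\end{enumerate}
The same conditions define a class $\G_{\R^4}$ of metrics on $\R^4$.
\end{definition}

Clearly $\gB\in\G$, and Theorem \ref{DG} applies to $\G_{\R^4}$. In both classes $b\to\infty$, and the decay of $K_{12}$ and $K_{13}$ gives
\begin{equation}\label{asym}
p=2+O(s^{-1}),\qquad q=O(s^{-2}),\qquad c=4+O(s^{-1}).
\end{equation}
By a Ricci flow we mean the maximal solution, on an interval $[0,T)$, with bounded curvature on compact time intervals. It stays invariant. If $T<\infty$, its curvature is unbounded.

\subsection{Preservation of $\G$}

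\begin{lemma}\label{preserved}
The Ricci flow preserves $\G$ and $\G_{\R^4}$.
\end{lemma}

\begin{proof}
Let $w$ be a smooth positive function which equals the initial distance $s$ outside a compact set. On compact time intervals, $\nabla w$ and $\nabla^2w$ are bounded. So $Ce^{Ct}w^{-3-j}$ is a barrier for $|\nabla^j\Rm|$, by induction on $j$, and $Ce^{Ct}w^{-4}$ is a barrier for $|R|$. Since $\partial_t\log c=O(s^{-3})$, condition ii) persists. We note that the same barriers work on any exterior region and bounded time interval on which the curvature and its derivatives are bounded.

The inequalities in i) hold on the orbit $s=0$ and in the limit $s\to\infty$, so we need only consider interior extrema. The bound $u\leq1$ follows from \eqref{box}. In \eqref{ye} the coefficient of $y$ is bounded above; on $\R^4$ this is because the bracket tends to $4$ at the origin. Hence $p\geq u$. Then \eqref{qe} gives $q\geq0$. It also gives $q\leq2/\sqrt3$, as $2p^2+6u^2\geq4\sqrt3\,up$. Finally $4uq-pq^2/u^2\leq4u^4/p$, so the bracket in \eqref{pe} is negative when $p>2$.
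\end{proof}

\subsection{Curvature bounds}
Bounds like the next two appear in \cite{Hughes} and \cite{App} respectively. We need them with constants which do not depend on time.

\begin{lemma}\label{cbound}
Along a Ricci flow in $\G$ or $\G_{\R^4}$ we have $c^{2+j}|\nabla^j\Rm|\leq C_j$, with constants depending only on the initial bounds for these quantities. In particular $|\partial_tc^2|\leq C$.
\end{lemma}

\begin{proof}
We use Shi's local estimates, in the form which allows bounds on the initial derivatives \cite[Theorem 3.29]{MT}. They reduce the claim to the case $j=0$.

If that case fails, there are flows with uniform initial bounds and points $(x_i,t_i)$ at which $D_i=c^2|\Rm|\to\infty$ and $D_i$ is at least half the supremum of $c^2|\Rm|$ up to time $t_i$. Rescale so that $|\Rm|(x_i,t_i)=1$. We have $|c_s|\leq2$ and $|\partial_tc^2|\leq CD_i$. So on a backward parabolic neighbourhood of fixed size, truncated at the initial time, $c^2\geq D_i/2$ and $|\Rm|\leq4$. Hence $|\nabla\Rm|\leq C$ at time $t_i$ on a radial segment $I$ of fixed length going outwards from $x_i$.

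On $I$, the quantities $p/b$, $q/c$, $K_{12}$, $K_{13}$ and $K_*$ tend to zero uniformly. Since
\[
K_{01}=-(p/b)_s-(p/b)^2,\qquad K_{03}=-(q/c)_s-(q/c)^2,
\]
the integrals of $K_{01}$ and $K_{03}$ over subintervals of $I$ tend to zero. These functions are equicontinuous, so they also tend to zero. This contradicts $|\Rm|(x_i,t_i)=1$.
\end{proof}

\begin{lemma}\label{bbound}
Suppose that a Ricci flow in $\G$, with $T\leq\infty$, satisfies
\begin{equation}\label{H}
b\leq b_1\quad\text{wherever }c\leq1,
\end{equation}
for a constant $b_1$ independent of time. Then on the set $\{c\leq1\}$, with constants independent of time,
\[
|q-1|\leq C\sqrt u,\qquad c\geq\kappa s,\qquad b^{2+j}|\nabla^j\Rm|\leq C_j .
\]
\end{lemma}

\begin{proof}
Put $z=q/u$. Using \eqref{box}, $zp\leq z^2+\frac14p^2$ and $p\leq\frac94$, we find that where $u\leq\frac18$,
\[
\mathcal L\sqrt u=\frac{\sqrt u}{2b^2}\Big(4-4u^2+\tfrac32z^2-zp-\tfrac12p^2\Big)\geq\frac{\sqrt u\,(1+z^2)}{16b^2}.
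\]
By \eqref{qe}, $|\mathcal Lq|\leq Cu(1+z)/b^2$. So for large $A$, the functions $A\sqrt u\pm(q-1)$ are strict supersolutions of $\mathcal L$ where $u\leq\frac18$. They vanish on the bolt. For large $A$ they are nonnegative on $\{c\leq1\}$ at $t=0$, and wherever $u\geq\min(\frac18,b_1^{-1})$, which includes the set $\{c=1\}$. The maximum principle gives the first estimate.

Choose $u_1>0$ so small that, within $\{c\leq1\}$, $u\leq u_1$ implies $q\geq\frac12$ and $bu_s=q-up>0$. Then $\{u\leq u_1\}$ meets $\{c\leq 1\}$ in an interval starting at the bolt, on which $c\geq s/2$. Beyond this interval $p\geq u\geq u_1$, so $c\geq u_1b\geq\kappa s$.

For the last estimate it again suffices to treat $j=0$. Otherwise choose points of $\{c\leq1\}$ at which $b^2|\Rm|\to\infty$ and is at least half its supremum over this set up to that time. The curvature at these points tends to infinity, by \eqref{H}. Rescale so that it equals $1$. By Lemma \ref{cbound}, the rescaled $c$ is bounded on a unit parabolic neighbourhood, which therefore lies in the set under consideration. As before, $|\nabla\Rm|\leq C$ on an outward segment $I$ of fixed length.

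On $I$ we have $b\to\infty$, so $u\to0$ and $q\to1$ uniformly. In particular $c$ stays away from zero in the interior of $I$. There $K_{12}$, $K_{13}$ and $K_*$ tend to zero, and so do the integrals of $K_{01}$ and of $cK_{03}=-q_s$ over subintervals. By equicontinuity $\Rm\to0$ on $I$, a contradiction.
\end{proof}

\subsection{A criterion for collapse}
We say that metrics on $M$ converge \emph{off the bolt} if $b$ and $c$, as functions of the distance to the bolt, converge in $C^\infty_{\mathrm{loc}}(0,\infty)$.

\begin{lemma}\label{trap}
Consider a Ricci flow in $\G$, times $t_i<T$ and scales $l_i>0$. Suppose that $l_i^{-2}g(t_i)$ converges off the bolt to a metric for which $b\to0$ and $u\to1$ as $s\to0$. Then $T<\infty$ and $(T-t_i)/l_i^2\to0$.
\end{lemma}

\begin{proof}
We work with the rescaled flows, translated to start at time $0$. Let $Z=b^2-\frac54c^2$. Fix $\delta>0$ such that the limit has $b^2<\frac98c^2$ for $0<s\leq\delta$, and let $\Sigma_i$ be the orbit at distance $\delta$ from the bolt at time $0$. By Lemma \ref{cbound}, there is $\theta>0$ such that, for large $i$, $Z<0$ on $\Sigma_i$ until time $\theta$ or until the flow ends.

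Let $Z_i(t)$ be the maximum of $Z$ inside $\Sigma_i$. It is positive, since $Z=b_0^2$ on the bolt. Also $Z_i(0)\to0$, since $Z\leq b^2$ and $b$ is increasing in $s$. At a point where the maximum is attained, we have $p=\frac54uq$ and $u^2\leq\frac45$; this holds on the bolt too. By \eqref{box} and $q^2\leq\frac43$,
\[
\Box Z=4u^2+5u^4-8+5q^2\big(1-\tfrac54u^2\big)\leq 4u^2+5u^4-8+\tfrac{20}3\big(1-\tfrac54u^2\big).
\]
The right hand side is convex in $u^2$, with values $-\frac43$ at $u^2=0$ and $-\frac85$ at $u^2=\frac45$. So $0<Z_i(t)\leq Z_i(0)-\frac43t$. For large $i$, the rescaled flow must therefore end by time $\frac34Z_i(0)$.
\end{proof}

\section{Finite time singularities in $\G$}\label{sing}

The purpose of this section is to prove the following.

\begin{proposition}\label{singular}
Every Ricci flow in $\G$ with $T<\infty$ has properties i)--v) of Theorem \ref{main}.
\end{proposition}

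Write $\tau=T-t$. Since $|\partial_tc^2|\leq C$, an orbit on which $c=2$ at a time sufficiently close to $T$ has $c>1$ until time $T$. On and outside this orbit the curvature stays bounded. Hence \eqref{H} holds, and the decay conditions of Definition \ref{class} hold uniformly up to time $T$. By Lemmas \ref{cbound} and \ref{bbound},
\begin{equation}\label{global}
|\Rm|\leq C\max(1,b^{-2}).
\end{equation}
So $|\partial_tb^2|\leq C$ where $b$ is bounded, and $b$ has a limit at each point as $t\uparrow T$. Because the curvature is unbounded and $b\geq b_0$, the limit on the bolt is zero. Thus $b_0^2\leq C\tau$.

\subsection{Convergence to FIK}

\begin{proof}[Proof of ii)]
Fix a point $o$ on the bolt and times $T_j\uparrow T$. Let $v_j$ be the conjugate heat kernel based at $(o,T_j)$. We use its Gaussian decay and Perelman's entropy formula \cite{Per}, both of which are valid for complete flows of bounded curvature \cite{CTY}.

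By \eqref{box}, $\Box b^2\geq-C$ and $\Box b^4\geq-Cb^2$. Integrating against $v_j$ gives
\[
\int b^2v_j\,dV\leq C\tau,\qquad \int b^4v_j\,dV\leq C\tau^2 .
\]
In particular $\{c>1\}$ has $v_j$-measure at most $C\tau$. On $\{c\leq1\}$, Lemma \ref{bbound} gives $\Box c^2\leq-\kappa$, and $\Box c^2\leq0$ everywhere. So for small $\tau$ we have $\int c^2v_j\,dV\geq\frac\kappa2(T_j-t)$. Since $c\leq b$, these three bounds show that, for suitable constants and $T_j-t\geq\tau/2$,
\begin{equation}\label{mass}
\text{the set }\{c\geq\kappa\sqrt\tau,\ b\leq C\sqrt\tau\}\text{ has $v_j$-measure at least }\kappa.
\end{equation}

By local parabolic estimates, a subsequence of the $v_j$ converges to a solution $v=(4\pi\tau)^{-2}e^{-f}$ of the conjugate heat equation. It has total mass at most $1$ and satisfies \eqref{mass}. The $\mathcal W$-entropy of $v_j$ is nonpositive. At $t=0$ it is bounded below independently of $j$, because $g(0)$ has bounded geometry. The entropy formula and Fatou's lemma give
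\begin{equation}\label{entropy}
\int_0^T\tau\int_M\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2v\,dV\,dt<\infty .
\end{equation}

Take any sequence $t_i\uparrow T$, and rescale parabolically by $\tau_i=T-t_i$. Lemmas \ref{cbound} and \ref{bbound} control the rescaled flows on each region $\{\delta\leq s\leq\delta^{-1}\}$, for a time depending on $\delta$ in both directions. After passing to a subsequence, the flows and the rescaled $v$ converge smoothly on a spacetime neighbourhood of the slice $(0,\infty)\times S^3$. The limit of $v$ is nonzero on this slice by \eqref{mass}, and so is positive by the strong maximum principle. The integral in \eqref{entropy} is scale invariant and its tails tend to zero. So the limit slice satisfies $\Ric+\nabla^2f=\frac12g$.

Averaging $f$ over $U(2)$ preserves this equation and, by Jensen's inequality, the finiteness of $\int e^{-f}dV$. The limit has $R\geq0$, since $R$ is bounded below before rescaling. If the limit of $b_0$ is zero, then $b\leq\frac94s$, so $u\geq\kappa$ and $\chi$ is bounded. If it is positive, then $p\leq Cs$ by the curvature bound, and $\chi$ is again bounded near $s=0$. Therefore Lemma \ref{shrinker} applies.

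The case $b=c=s$ is excluded by Lemma \ref{trap} with $l_i^2=\tau_i$. So the limit is FIK. In particular $b_0^2/\tau_i\to4$, and by Lemma \ref{bbound} the convergence is smooth across the bolt. Since the sequence was arbitrary, $\tau^{-1}g(t)$ converges to FIK. The Type I bound follows from \eqref{global}.
\end{proof}

\begin{proof}[Proof of i) and iii)]
The curvature blows up on the bolt by \eqref{FIKric}. Suppose that $b(x,t)\to0$ at a point $x$ off the bolt. Then $b^2(x,t)\leq C\tau$, so $x$ stays in a compact region of the rescaled flow. By ii) and \eqref{FIKric},
\[
\partial_t\log u(x,t)=\Ric_1-\Ric_3\geq\kappa/\tau
\]
for $t$ near $T$. This contradicts $u\leq1$. Hence, by \eqref{global}, the curvature is locally bounded off the bolt, and $g(t)$ converges smoothly there to a metric $g(T)$.

Since $b^2(x,T)\leq b^2(x,t)+C\tau$ near the bolt, $b(x,T)\to0$ as $x$ approaches the bolt. Let $b(x,T)=\delta$, and fix a small $\eta>0$. During the time interval $[T-\eta\delta^2,T]$ we have $b^2(x,t)=\delta^2(1+O(\eta))$. By Lemma \ref{bbound}, the values of $u,p,q$ at $x$ change by $O(\eta)$. At the start of the interval, by ii), they approach the values of FIK at $b^2=\eta^{-1}+O(1)$ as $\delta\to0$. Letting $\delta\to0$ and then $\eta\to0$, we see that for $g(T)$,
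\begin{equation}\label{cone}
(u,p,q)\to(2^{-1/4},2^{-1/4},2^{-1/2})\qquad\text{as }b\to0.
\end{equation}
Together with the derivative bounds of Lemma \ref{cbound}, this proves iii).
\end{proof}

\subsection{Flowing through the singularity}

\begin{proof}[Proof of iv) and v)]
Use $\beta=b(\cdot,T)\in(0,\infty)$ as a fixed radial coordinate, so that
\[
g(T)=(\chi u)^{-2}d\beta^2+\beta^2(\sigma_1^2+\sigma_2^2+u^2\sigma_3^2).
\]
Fix a smooth function $\theta$ on $\R$ which is $0$ on $(-\infty,-2]$, is $1$ on $[0,\infty)$, and has $0\leq\theta'\leq1$. Define a metric $g^\delta$ on $\R^4$, flat near the origin, by replacing $u$ and $\chi$ with
\[
u_\delta=1+\theta\big(\log\tfrac\beta\delta\big)(u-1),\qquad \chi_\delta=1+\theta\big(\log\tfrac\beta\delta\big)(\chi-1).
\]
Its value of $q$ is $\chi_\delta u_\delta(u_\delta+\beta\partial_\beta u_\delta)$. By \eqref{cone}, $\beta\partial_\beta u\to0$ and $\chi\to1$ as $\beta\to0$. So $g^\delta\in\G_{\R^4}$ for small $\delta$, with uniform bounds for $c^{2+j}|\nabla^j\Rm|$. The Ricci flows $g^\delta(t)$, $t\geq T$, are immortal by Theorem \ref{DG}, and satisfy Lemma \ref{cbound} uniformly in $\delta$.

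Fix an orbit $\Sigma$ inside which $g(T)$ has $u\geq\frac34$. There is $T'>T$, independent of small $\delta$, such that on $\Sigma\times[T,T']$ we have $u\geq\frac12$ and $c\geq\kappa$. Outside $\Sigma$ the curvature is uniformly bounded. Inside $\Sigma$, the minimum principle and \eqref{box} give $p\geq u\geq\frac12$. Hence $c\geq s/4$ there, and the metrics are uniformly noncollapsed.

We claim that $(t-T)|\Rm|\leq C$ on $(T,T']$, uniformly in $\delta$. If not, rescale at almost maximal points of this quantity. By Lemma \ref{cbound} these points stay at bounded rescaled distance from the origin. We obtain a nonflat ancient flow on $\R^4$ with
\[
\tfrac12\leq u\leq1,\qquad u\leq p\leq\tfrac94,\qquad c^{2+j}|\nabla^j\Rm|\leq C_j .
\]
Suppose that the infimum of $u$ over this spacetime is less than $1$. Rescale so that $b=1$ along a minimising sequence, and pass to a limit on a backward parabolic neighbourhood. The limit attains the infimum, which contradicts \eqref{box}. So $u\equiv1$, and \eqref{pe} becomes
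\[
p_t=p_{ss}+\frac pbp_s+\frac{2p(1-p^2)}{b^2}.
\]
The same argument applied to $\sup p$ gives $p\equiv1$. The ancient flow is therefore flat, and the claim follows.

By Hamilton's compactness theorem, a subsequence of the $g^\delta(t)$, based at the origin, converges to a complete invariant flow $g^+(t)$ on $\R^4\times(T,T']$. Inside $\Sigma$, the claim and Lemma \ref{cbound} give $|\Rm|\leq C/(\beta^2+t-T)$. So the subsequence can also be taken to converge smoothly on $\{\beta>0\}\times[T,T']$. This identifies $\{\beta>0\}$ with an open subset of $\R^4$ on which $g^+(t)\to g(T)$ smoothly as $t\downarrow T$. For small $\beta$, the region enclosed by the orbit with coordinate $\beta$ has diameter at most $C(\beta^2+t-T)^{1/2}$. This gives the Gromov-Hausdorff convergence.

The barriers of Lemma \ref{preserved} hold outside $\Sigma$ uniformly in $\delta$, so $g^+(T')\in\G_{\R^4}$. Theorem \ref{DG} now gives v). This completes the proof of Proposition \ref{singular}.
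\end{proof}

\section{Ricci flow below the energy of Taub-Bolt}\label{energysection}

\subsection{Mass and energy}
We define the ADM mass by
\[
\m(g)=\frac1{16}\lim_{s\to\infty}(4bc-J_s),
\]
so that $\m(g_m)=m$. This is different from the quantity $1/c(\infty)$ called the mass in \cite{DG,Hughes}. The limit exists for $g\in\G$, since by \eqref{Jss} and \eqref{asym},
\[
(4bc-J_s)_s=\tfrac12JR-c(p-2)^2-2bq(p-2)+cu^2=O(s^{-2}).
\]
It is constant along the flow, because $\partial_t(4bc-J_s)=O(s^{-2})$.

Let $\phi_0$ be the smooth radial solution of $4\Delta\phi_0=R\phi_0$ which equals $1$ on the bolt. Both $RJ$ and $1/J$ are integrable at infinity. So $\phi_0$ and $J\partial_s\phi_0$ have finite limits $\alpha$ and $\Phi$ at infinity, which are not both zero.

\begin{definition}\label{energy}
Let $g\in\G$. If $\phi_0>0$ and $\alpha>0$, put $\phi=e^{-f/2}=\phi_0/\alpha$ and
\[
\lambda(g)=\int_M(4|\nabla\phi|^2+R\phi^2)\,dV=\int_MR\phi\,dV=\frac{8\pi^2\Phi}\alpha,\qquad \E(g)=\m(g)-\frac{\lambda(g)}{64\pi^2}.
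\]
Otherwise put $\E(g)=\infty$.
\end{definition}

If $R\geq0$, then $\phi_0$ is nondecreasing and $\E(g)\leq\m(g)$. The next lemma is the symmetric case of the monotonicity in \cite{KO}, without any assumption that $g$ is close to a Ricci flat metric.

\begin{lemma}\label{monotone}
If $\E(g(0))<\infty$, then $\E(g(t))$ stays finite and
\[
\frac{d\E}{dt}=-\frac1{32\pi^2}\int_M|\Ric+\nabla^2f|^2e^{-f}dV .
\]
The right hand side vanishes only at $\gB$.
\end{lemma}

\begin{proof}
Since $\partial_tR=O(s^{-5})$, the integral equation for $\phi_0$ shows that $\phi_0$ (in the supremum norm), $\alpha$ and $\Phi$ are differentiable in $t$. So finiteness of $\E$ is an open condition. The equation for $\phi$ is
\begin{equation}\label{Rf}
R+2\Delta f-|\nabla f|^2=0 .
\end{equation}
Perelman's first variation formula \cite{Per} gives $d\lambda/dt=2\int\langle\Ric,\Ric+\nabla^2f\rangle e^{-f}dV$. By \eqref{Rf} and the Bianchi identity, $e^{-f}(\Ric+\nabla^2f)$ is divergence free, and the stated formula follows. The boundary terms vanish because the orbits have volume $O(s^2)$, while $\Ric,\nabla^2f=O(s^{-3})$, $\nabla\Ric=O(s^{-4})$, $\nabla f=O(s^{-2})$ and $\partial_tf\to0$.

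At a first time when $\E=\infty$, we would have $\phi_0\geq0$, hence $\phi_0>0$, and therefore $\alpha=0$ and $\Phi<0$. Then $\lambda\to-\infty$ as this time is approached, contradicting monotonicity.

If $\Ric+\nabla^2f=0$, then \eqref{Rf} says that $e^{-f}$ is harmonic, so it is constant. By Lemma \ref{flat}, $g=\gB$.
\end{proof}

Following the idea of \cite{LLS}, we put $\tilde g=\phi^{4/3}g$. This metric has the same function $u$ as $g$, and it satisfies \eqref{asym}. With $\psi=\phi^{2/3}$, we have $\tilde R=\psi^{-3}(R\psi-6\Delta\psi)$, and the quantity $4bc-J_s$ for $\tilde g$ is $\psi^2(4bc-J_s)-3\psi\psi_sJ$. Hence
\begin{equation}\label{conformal}
\tilde R=\tfrac43|\nabla\log\phi|_{\tilde g}^2\geq0,\qquad \m(\tilde g)=\E(g).
\end{equation}

\subsection{A sharp mass inequality}

\begin{proposition}\label{penrose}
Let $g$ be an invariant metric on $M$ with $R\geq0$ which satisfies \eqref{asym} and has finite mass. Suppose that $\max u\geq u_*$, and let $s_1$ be the first orbit on which $u=u_*$.
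\begin{enumerate}[i)]
\item At $s_1$ we have $J_s<2\sqrt3\,bc$.
\item If $\max u=u_*$, then $\m(g)\geq\frac54$, with equality only for $\gB$.
\end{enumerate}
\end{proposition}

\begin{proof}
Where $u\leq u_*$, we compare $g$ with either branch of Taub-Bolt by putting
\[
\Psi=b^2H_\pm(u^2)-J_s .
\]
Write $H$ and $\rho$ for $H_\pm(u^2)$ and $\rho_\pm(u^2)$. Since $dH/d(u^2)=\rho$ and $(u^2)_s=2u(q-up)/b$, equation \eqref{Jss} gives
\[
\Psi_s=\tfrac12JR+b\big[2pH+2\rho u(q-up)-u(4-u^2+p^2)-2pq\big].
\]
Substitute $q=H-2up-\Psi/b^2$ and use the last identity in \eqref{HJ}. The result is
\begin{equation}\label{key}
\Psi_s=\tfrac12JR+3c\,(p-\rho u)^2+\frac{2(p-\rho u)}b\,\Psi .
\end{equation}
So the inequality $\Psi\geq0$ propagates outwards.

Use $H_-$ on $[0,s_1]$. On the bolt $\Psi=0$, since $H_-(0)=1$. Hence $\Psi(s_1)\geq0$, and i) follows from \eqref{Hstar}.

If $\max u=u_*$, use $H_+$ on $[s_1,\infty)$. The two definitions of $\Psi$ agree at $s_1$, so $\Psi\geq0$ everywhere. By \eqref{Hasym},
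\[
\Psi=4bc-J_s-\tfrac54c^2+o(1)\to16\,\m(g)-20 ,
\]
which proves the inequality.

The coefficient of $\Psi$ in \eqref{key} is $O(s^{-2})$. So equality forces $\Psi\equiv0$ and $p\equiv\rho u$. Then $b_s$ and $bu_s=q-up$ are the same functions of $u$ as they are for $\gB$. It follows that $g$ is a rescaled piece of $\gB$ on $[0,s_1]$. By smoothness $u_{ss}(s_1)<0$, so $u$ decreases after $s_1$, and the remainder of $g$ is a piece of $\gB$ with the same scale. The scale is fixed by $c\to4$.
\end{proof}

Part i) gives control of the end which does not depend on the metric.

\begin{lemma}\label{exterior}
There are universal constants $b_1$ and $C$ with the following property. If $g\in\G$ has $\E(g)\leq\frac54$ and $\max u\geq u_*$, then $\E(g)>0$, and on $\{b\geq b_1\}$,
\[
|c-4|+|\log\phi|\leq Cb^{-1/2}\leq1,\qquad m_H(\tilde g)\leq\E(g).
\]
Here $m_H=r(1-\zeta^2)$, where $r=\sqrt J/4$ and $\zeta=J_s/(4bc)$.
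\end{lemma}

\begin{proof}
The quantity $m_H$ is twice the Hawking mass of the spheres in the quotient metric $\frac c4(ds^2+b^2(\sigma_1^2+\sigma_2^2))$, and we use Geroch's monotonicity \cite{Ger}. At infinity $\zeta\to1$ and $m_H\to\m$. For any invariant metric, $r_s=2r\zeta/b$, and \eqref{Jss} gives
\begin{equation}\label{geroch}
(m_H)_s=r_s\Big(\tfrac14u^2+\tfrac18b^2R+\tfrac3{16}b^2(\log c)_s^2\Big).
\end{equation}

We apply this to $\tilde g$. By Proposition \ref{penrose} i), there is a last orbit on which $\zeta=\sqrt3/2$; let $r=r_1$ there. Beyond it $\zeta>\sqrt3/2$, so $r$ is increasing. By \eqref{conformal} and \eqref{geroch},
\[
\frac{dm_H}{dr}\geq\tfrac34r^2\Big(\tfrac34(\log\tilde c)_r^2+\tfrac23(\log\phi)_r^2\Big).
\]
Thus $m_H$ increases from $r_1/4$ to $\E(g)$. It follows that $\E(g)>0$ and $r_1\leq5$. By the Cauchy-Schwarz inequality, $|\log(\tilde c/4)|+|\log\phi|\leq Cr^{-1/2}$ for $r\geq5$.

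Finally, $c=\phi^{-2/3}\tilde c$ and $b=4\phi^{-2/3}r/\sqrt{\tilde c}$, so $b$ is comparable to $r$ in this region. As $b$ is increasing in $s$, the region contains $\{b\geq b_1\}$ for a universal $b_1$.
\end{proof}

\subsection{Proof of Theorem \ref{threshold}}
If $\max u=u_*$, apply Proposition \ref{penrose} to $\tilde g_0$. By \eqref{conformal} we are in the case of equality, so $\tilde g_0=\gB$ and $\phi\equiv1$. This proves c).

Otherwise $g_0\neq\gB$, so $\E(g(t))<\frac54$ for all $t>0$ by Lemma \ref{monotone}. By c), the continuous function $\max u(\cdot,t)$ never takes the value $u_*$. In case b) it stays below $u_*$. A finite time singularity would be modelled on FIK by Proposition \ref{singular}, and FIK has $\sup u=2^{-1/4}>u_*$. So the flow is immortal.

In case a) we have $\max u>u_*$ for all time. By Proposition \ref{singular} it suffices to show that $T<\infty$. Suppose that $T=\infty$. Lemma \ref{exterior} holds at all times. It implies \eqref{H}, so Lemma \ref{bbound} applies. It also gives $\E>0$, so by Lemma \ref{monotone} there are times $t_i\to\infty$ at which
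\[
\int_M|\Ric+\nabla^2f|^2e^{-f}dV\to0 .
\]

At these times $b_0\leq b_1$ and $\kappa\min(s,1)\leq c\leq2s$. By Lemma \ref{cbound}, a subsequence of the $g(t_i)$ converges off the bolt. In the limit, $c\to0$ as $s\to0$, and $c\to4$ as $s\to\infty$ by Lemma \ref{exterior}. The functions $\phi$ solve linear ODEs whose coefficients converge, and they are bounded above and below on $\{b\geq b_1\}$. So they subconverge to a positive solution on $(0,\infty)$ which tends to $1$ at infinity.

The limit satisfies $\Ric+\nabla^2f=0$. Together with \eqref{Rf}, this gives $R+|\nabla f|^2=0$. But $R\geq-2/t$ along the flow, so the limit has $R\geq0$. Hence $\phi\equiv1$ and the limit is Ricci flat. By Lemma \ref{flat} it is $g_m$ for some $m$, and $m\geq1$ because $c\to0$ at the inner end.

Passing to the limit in the bound for $m_H$ in Lemma \ref{exterior}, and then letting $s\to\infty$, we get $m\leq\lim\E(g(t_i))<\frac54$. If $m>1$, then $u\to0$ at the inner end. The estimate $|q-1|\leq C\sqrt u$ then forces $\rho_m=2$, that is $m=\frac54$, which is impossible. So the limit is $\gN$, for which $b\to0$ and $u\to1$ as $s\to0$. Lemma \ref{trap} with $l_i=1$ now gives $T<\infty$, a contradiction. \qed

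\section{Proof of Theorem \ref{main}}\label{final}

\subsection{The unstable direction}
In this section the background metric is $\gB$, and a dot denotes the first variation along $\gB+\epsilon h$. We must relate the change in the size of the bolt to the change in $\max u$. For an invariant tensor $h$, put
\[
\xi(h)=(\log u)^{\textstyle\cdot}-\xi_0\,(\log J)^{\textstyle\cdot},\qquad \xi_0=\frac{(\log u)_s}{(\log J)_s}=\frac{q-up}{q+2up}.
\]
The function $\xi(h)$ does not change when a radial Lie derivative of $\gB$ is added to $h$. The function $\xi_0$ is smooth on $M$ and equals $1$ on the bolt. It is positive for $s<s_*$, has a simple zero at $s_*$, and is negative for $s>s_*$. Therefore
\begin{equation}\label{xi}
\xi(h)(0)=-3\,\dot b_0/b_0,\qquad (\max u)^{\textstyle\cdot}=u_*\,\xi(h)(s_*).
\end{equation}
A similar reduction to a single function was found by Kol \cite{Kol} for the Schwarzschild metric.

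\begin{proposition}\label{mode}
On invariant $L^2$ tensors, the positive spectrum of $\Delta_L$ consists of one simple eigenvalue $\Lambda$. Its eigentensors change the area of the bolt. If $k$ is one which decreases the area, then $\xi(k)>0$ everywhere.
\end{proposition}

\begin{proof}
Since $\Rm\to0$ at infinity, the positive spectrum is discrete, and the corresponding eigentensors decay exponentially with all their derivatives. It is known to be nonempty \cite{BO,HughesAncient}. For a quick check in the invariant class, take $h=\varphi\,(ds^2+c^2\sigma_3^2-b^2(\sigma_1^2+\sigma_2^2))$. Then
\[
\langle\Delta_Lh,h\rangle_{L^2}=128\pi^2\int_2^\infty\Big[\big(4-(4+2\rho^2)X\big)\varphi^2-\big(\rho^2-\tfrac52\rho+1\big)\varphi_\rho^2\Big]d\rho .
\]
For $\varphi=\rho^{-2}-\rho^{-4}$, the first term integrates to $\frac{123}{3360}$. Since $|\varphi_\rho|\leq2\rho^{-3}$, the integral of the second is at most $\frac{119}{3360}$.

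We claim that there is a function $W$, smooth for $s>0$, such that every invariant $h$ with $\dot R=0$ satisfies
\begin{equation}\label{master}
\xi(-2\dot\Ric)=\Delta\xi(h)+W\xi(h).
\end{equation}
As $J_s>0$, we may add a Lie derivative to $h$ to make $\dot J=0$; this does not change $\dot\Ric$. Writing $\xi=\xi(h)$, we then have $(\log u)^{\textstyle\cdot}=\xi$ and $(\log b)^{\textstyle\cdot}=-\xi/3$. Let the variation of $ds$ be $n\,ds$. Linearising \eqref{key} shows that
\[
\dot\Psi=b^2\big(nH-\tfrac23H\xi+2\rho u^2\xi\big)
\]
is constant on each branch. It vanishes on the bolt and is continuous at $s_*$, so it is zero. This gives $n=\frac23\xi_0\xi$. Now linearise the identities
\[
\Ric_1-\Ric_3=\Delta\log u+\frac{4-4u^2}{b^2},\qquad -2\Ric_1-\Ric_3=\Delta\log J+\frac{2u^2-8}{b^2}.
\]
On radial functions the variation of the Laplacian is $-2n\Delta-n_s\partial_s$. When we subtract $\xi_0$ times the second identity from the first, the terms in $n_s$ cancel. What remains is \eqref{master}.

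The tensor $h=\gB$ has $\dot\Ric=0$ and $\xi(h)=-\frac32\xi_0$. So $\Delta\xi_0+W\xi_0=0$, and in particular $W$ is smooth across the bolt.

Let $\Delta_Lk=\Lambda k$ with $\Lambda>0$ and $k\neq0$. The trace and divergence of $k$ are $L^2$ eigensections of $\Delta$ with positive eigenvalue, so they vanish. Thus $-2\dot\Ric=\Lambda k$ and $\dot R=0$, and $\xi=\xi(k)$ solves $\Delta\xi+W\xi=\Lambda\xi$. Therefore
\begin{equation}\label{wronskian}
J(\xi_0\xi_s-\xi\,\partial_s\xi_0)=\Lambda\int_0^sJ\xi_0\xi\,ds .
\end{equation}
If $\xi(0)=0$, then $\xi\equiv0$ and $n\equiv0$. In that case $k$ is a Lie derivative, so $\Lambda k=-2\dot\Ric=0$, a contradiction. Hence $\Lambda$ is simple and, by \eqref{xi}, $\dot b_0\neq0$.

Suppose that $\dot b_0<0$, so that $\xi(0)>0$. By \eqref{wronskian}, $\xi/\xi_0$ is increasing on $[0,s_*)$, so $\xi>0$ there. Evaluating \eqref{wronskian} at $s_*$ gives $\xi(s_*)>0$. If $\xi$ vanished at some $s_2>s_*$, integration by parts would give
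\[
\int_{s_2}^\infty J\Big(\xi_0^2\big((\xi/\xi_0)_s\big)^2+\Lambda\xi^2\Big)ds=0,
\]
which is impossible. So $\xi>0$ everywhere. Finally, eigenfunctions of $\Delta+W$ with different eigenvalues are orthogonal, so they cannot both be positive. Hence $\Lambda$ is unique.
\end{proof}

\subsection{Small perturbations}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g_\epsilon=\gB+\epsilon h$ and $a=\langle h,k\rangle_{L^2}\neq0$. On $\gB$ we have $u\leq u_*$, $\chi\geq2$, $p<2$ and $\kappa(1+s)^{-2}\leq q\leq1$. The perturbation changes $q$ by $O(\epsilon(1+s)^{-3})$. So $g_\epsilon\in\G$ for small $\epsilon$, and the decay of $h$ gives $\m(g_\epsilon)=\frac54$.

The scalar curvature of $g_\epsilon$ is $\epsilon\dot R+O(\epsilon^2(1+s)^{-4})$. Here $\dot R=O(s^{-4})$ is the divergence of a vector field of size $O(s^{-3})$, so its integral is zero. Since $\phi=1+O(\epsilon)$, we obtain
\begin{equation}\label{E0}
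\E(g_\epsilon)\leq\tfrac54+C_0\epsilon^2,
\end{equation}
where $C_0$ depends only on $h$.

Fix $t_1>0$, to be chosen below. For small $\epsilon$, the Ricci-DeTurck flow with background $\gB$ starting at $g_\epsilon$ exists on $[0,t_1]$. It is isometric to the Ricci flow by equivariant diffeomorphisms, and it satisfies
\[
\hat g_\epsilon(t)=\gB+\epsilon h(t)+O(\epsilon^2),\qquad h(t)=e^{t\Delta_L}h,
\]
in every $C^j$ norm. The barrier of Lemma \ref{preserved}, applied to the linear equation for the Ricci tensor, gives $|\Ric|\leq C\epsilon(1+s)^{-4}$ on $[0,t_1]$. So $f=O(\epsilon)$ in $C^2$.

Since $k$ is divergence free and decays exponentially, it is orthogonal to Hessians and Lie derivatives. Hence for $\hat g_\epsilon(t)$,
\[
\langle\Ric+\nabla^2f,k\rangle_{L^2}=-\tfrac\epsilon2\langle\Delta_Lh(t),k\rangle_{L^2}+O(\epsilon^2)=-\tfrac\epsilon2\Lambda ae^{\Lambda t}+O(\epsilon^2).
\]
By Lemma \ref{monotone}, \eqref{E0} and the Cauchy-Schwarz inequality,
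\[
\E(\hat g_\epsilon(t_1))\leq\tfrac54+\epsilon^2\Big(C_0-\frac{\Lambda a^2}{256\pi^2}\big(e^{2\Lambda t_1}-1\big)\Big)+O(\epsilon^3).
\]

By Proposition \ref{mode}, $e^{-\Lambda t}h(t)\to ak$ in $L^2$, and so locally smoothly. Choose $t_1$ so large that the coefficient of $\epsilon^2$ above is negative and $\xi(h(t_1))(s_*)$ has the sign of $a$. For all small $\epsilon$, the flow at time $t_1$ lies in $\G$ and has energy less than $\frac54$. By \eqref{xi}, $\max u-u_*$ has the sign of $a$ at that time. Theorem \ref{threshold} completes the proof.
\end{proof}

\begin{remark}\label{sharp}
Choose a compactly supported invariant $h$ with $\xi(h)(s_*)>0$ and $\langle h,k\rangle_{L^2}<0$. For small $\epsilon>0$, the metric $\gB+\epsilon h$ lies in $\G$, has $\max u>u_*$, and has energy at most $\frac54+C_0\epsilon^2$. Its flow is nevertheless immortal. So the energy bound in Theorem \ref{threshold} a) is optimal.
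\end{remark}

\subsection{The ancient solution}
An ancient flow coming out of $\gB$ was constructed in \cite{HughesAncient}. We need one which lies in $\G$, so we repeat the construction with a weight.

\begin{proof}[Proof of Corollary \ref{ancient}]
Let $\gB+e^{\Lambda t}k+\gamma_i(t)$ be the Ricci-DeTurck flow with $\gamma_i(-i)=0$. Then $\partial_t\gamma_i=\Delta_L\gamma_i+Q(e^{\Lambda t}k+\gamma_i)$, where $Q$ vanishes to second order and is linear in the second derivatives. Put
\[
\|\gamma\|^2=\sum_{j\leq10}\delta^j\int_M|\nabla^j\gamma|^2e^{2\delta\rho}\,dV .
\]
Since $\Delta_L\leq\Lambda$, integration by parts shows that if $\delta$ is small, the linear term contributes at most $\frac52\Lambda\|\gamma_i\|^2-\kappa\|\nabla\gamma_i\|^2$ to $\frac d{dt}\|\gamma_i\|^2$. The Sobolev inequality holds since $\gB$ has bounded geometry. So while $\|\gamma_i\|+e^{\Lambda t}$ is small, we can absorb the nonlinear terms and obtain
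\[
\tfrac d{dt}\|\gamma_i\|^2\leq3\Lambda\|\gamma_i\|^2+Ce^{4\Lambda t}.
\]
Hence $\|\gamma_i\|\leq Ce^{2\Lambda t}$ on $[-i,t_0]$, with $C$ and $t_0$ independent of $i$. A subsequence converges to an ancient solution
\[
\hat g(t)=\gB+e^{\Lambda t}k+O(e^{2\Lambda t}).
\]
By interior estimates, all derivatives of the error decay exponentially in space. The DeTurck vector field is $O(e^{\Lambda t})$, so integrating it from $t=-\infty$ gives a Ricci flow which converges to $\gB$ backwards in time.

For $t$ sufficiently negative, $\hat g(t)\in\G$ and $\m=\frac54$. An ancient flow of bounded curvature has $R\geq0$, so $\E\leq\frac54$. By \eqref{xi} and Proposition \ref{mode}, $\max u>u_*$. Now apply Theorem \ref{threshold} a).
\end{proof}

\end{document}
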